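\documentclass[12pt,letterpaper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Solvability of Lagrange's equation within the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every sufficiently large integer $n\equiv 4 \pmod{24}$ is a sum
of four squares of primes. The proof reduces Lagrange's equation to linear
patterns with two parameters, and it also applies to every set of positive
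density which is uniform enough in the sense of Gowers. We deduce that every
sufficiently large integer is a sum of at most eight squares of primes. The
number eight is best possible.
\end{abstract}

\section{Introduction}

\subsection{Linear and nonlinear patterns within subsets of $\N$}

A subset of $\N$ which behaves randomly is expected to contain many algebraic
patterns. For linear patterns this is well understood. Call a set of positive
density a \emph{WM set} if its indicator sequence is generic for a weakly
mixing system. Fish \cite{fish} determined the linear systems which are
solvable in all WM sets. The heart of his result is that a WM set contains the
pattern
\begin{equation}\label{pattern}
a_1s+b_1t+c_1,\ \ldots,\ a_js+b_jt+c_j \qquad (s,t\in\N)
\end{equation}
whenever the vectors $(a_i,b_i)\in\N^2$ are pairwise linearly independent. He
points out that his method does not extend to nonlinear equations.

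The primes behave in a similar way, once congruence obstructions are taken into
account. In particular, the patterns (\ref{pattern}) with $j=4$ were counted
in the primes by Green and Tao \cite{green-tao}.

We show that a quantitative form of this linear randomness is enough to solve
a nonlinear equation, namely Lagrange's equation
\begin{equation}\label{lagrange}
x_1^2+x_2^2+x_3^2+x_4^2=n .
\end{equation}
The square of a prime $p\ge5$ is congruent to $1$ modulo $24$. This leads to
the classical problem which we treat here:

\medskip
\noindent\textit{Is the equation \textup{(\ref{lagrange})} solvable in primes
for every sufficiently large $n\equiv4\pmod{24}$?}
\medskip

In 1938 Hua \cite{hua} proved the corresponding statement for five squares and
$n\equiv5\pmod{24}$. The conjecture that the answer is positive for four
squares has been approached in three ways.

The first is to allow exceptions. Kumchev and Zhao \cite{kumchev-zhao} showed
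that there are $O(X^{11/32+\varepsilon})$ exceptional $n\le X$. The second is
to ask for fewer primes. Greaves \cite{greaves} solved (\ref{lagrange}) with
two prime variables and two unrestricted ones. The third is to use almost
primes. This was begun by Br\"udern and Fouvry \cite{brudern-fouvry} and
continued by Heath-Brown and Tolev \cite{hb-tolev}. Tsang and Zhao
\cite{tsang-zhao} obtained solutions in which each variable has at most four
prime factors, and solutions in which one variable is prime and each of the
others has at most five prime factors.

\subsection{Uniform sets and a model for the primes}

We measure randomness by the third uniformity norm of Gowers \cite{gowers}.
Write $[N]=\{1,\ldots,N\}$. Functions on $[N]$ are extended to $\Z$ by zero.

\begin{definition}
For a finitely supported $f:\Z\to\R$ put
\[
\|f\|_{U^3(\Z)}^8=\sum_{x\in\Z}\ \sum_{h\in\Z^3}\
\prod_{\omega\in\{0,1\}^3}f(x+\omega\cdot h).
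\]
The \textbf{uniformity norm} of a function $f$ on $[N]$ is
\[
\|f\|_{U^3[N]}=\|f1_{[N]}\|_{U^3(\Z)}\big/\|1_{[N]}\|_{U^3(\Z)} .
\]
\end{definition}

\begin{definition}
A set $A\subset\N$ is \textbf{strongly uniform} if there is $\delta\in(0,1]$
such that for all large $N$
\[
\|1_A-\delta\|_{U^3[N]}\le\exp\left(-(\log\log N)^3\right).
\]
\end{definition}

\noindent\textbf{Example:} The set of integers with an even number of ones in
their binary expansion is strongly uniform. Indeed, Konieczny \cite{konieczny}
proved that in this case the norm, with $\delta=\frac12$, decays like a power
of $N$.

\medskip
For the primes the constant $\delta$ has to be replaced by a function which
reflects their distribution in residue classes. We use the model of Tao and
Ter\"av\"ainen \cite[Section 2]{tao-ter}. Given a large $N$, put
\[
Q=\exp\left((\log N)^{1/10}\right),\qquad W=\prod_{p<Q}p .
\]
As in \cite{tao-ter}, fix a small absolute constant $c_0>0$. An
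\emph{exceptional zero} is a real zero $\beta\in[1-c_0/\log Q,1)$ of
$L(s,\chi)$, where $\chi$ is a primitive real character of conductor
$\kappa\le Q$. By the Landau--Page theorem there is at most one such pair
$(\beta,\chi)$.

\begin{definition}
The \textbf{Siegel model} of the von Mangoldt function $\Lambda$ is
\[
\Lambda^\sharp(x)=\frac{W}{\varphi(W)}\,1_{(x,W)=1}
\left(1-x^{\beta-1}\chi(x)\right),\qquad x\in[N].
\]
If there is no exceptional zero, then the last factor is omitted and we put
$\kappa=1$.
\end{definition}

The following theorem is the one deep fact about primes that we use. It is due
to Leng (\cite{leng1}; see also \cite{leng2}, which treats the uniformity
norms of all orders). In these papers $\Lambda^\sharp$ is denoted by
$\Lambda_{\mathrm{Siegel}}$.

\begin{theorem}[Leng]\label{leng}
There is an absolute constant $c>0$ such that
\[
\|\Lambda-\Lambda^\sharp\|_{U^3[N]}\ll\exp\left(-(\log N)^{c}\right).
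\]
\end{theorem}

\subsection{Solvability of Lagrange's equation within the primes and within
uniform sets}

Our main result answers the question above.

\begin{theorem}\label{main}
Every sufficiently large integer $n\equiv4\pmod{24}$ is a sum of four squares
of primes. The number of such representations is at least $n/(\log n)^{C}$,
where $C$ is an absolute constant.
\end{theorem}

The same argument gives a result for sets of positive density.

\begin{theorem}\label{uniform}
Let $A\subset\N$ be strongly uniform. Then the equation
\textup{(\ref{lagrange})} is solvable within $A$ for every sufficiently large
$n$ which is not divisible by $8$.
\end{theorem}

The lower bound in Theorem \ref{main} is sharp up to the value of $C$, but we
do not obtain an asymptotic formula. Our argument needs a rate of uniformity,
so Theorem \ref{uniform} makes no claim about an arbitrary WM set.

Let us explain the idea. Suppose that $q_1$ is a product of $k$ distinct
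primes congruent to $1$ modulo $4$. There are $2^k$ pairwise non-associate
Gaussian integers $\gamma$ of norm $q_1$. For $u\in\Z[i]$ all the points
$\gamma u$ lie on one circle, and any one of them can serve as $x_1+ix_2$ in
(\ref{lagrange}) in place of any other. For $\gamma\ne\gamma'$ the four numbers
\[
\re(\gamma u),\quad \im(\gamma u),\quad \re(\gamma' u),\quad \im(\gamma' u)
\]
form a pattern of type (\ref{pattern}) in the two coordinates of $u$. So
Theorem \ref{leng} controls the variance of the number of $\gamma$ for which
both coordinates of $\gamma u$ are prime. We take $2^k$ to be a large power of
$\log n$. This pays for the sparseness of the primes and for the logarithms
lost in the Cauchy--Schwarz inequality. We treat the pair $(x_3,x_4)$ in the
same way, with a second modulus $q_2$. After this all four primes may be
replaced by the model, and the model is handled by classical methods.

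Several ingredients come from earlier work. The Cauchy--Schwarz step is of the
kind introduced by Daboussi and K\'atai \cite{katai}. Frantzikinakis and Host
\cite{fra-host} combined it, in quadratic rings, with uniformity norms. The
work closest to ours in method is that of Green and Sawhney
\cite{green-sawhney} on primes of the form $p^2+nq^2$, where factorization in
a quadratic field leads to linear forms and then to Leng's estimates. The use
of highly composite moduli to find integers with many representations as a sum
of two squares of primes goes back to Erd\H{o}s \cite{erdos}. The count in the
model is a variant of the work of Kloosterman \cite{kloosterman} and of
Br\"udern and Fouvry \cite{brudern-fouvry}.

The paper is organized as follows. In Section \ref{sec_proof} we deduce
Theorems \ref{main} and \ref{uniform} from two propositions, and we prove the
first of them, which is the reduction to linear patterns. In Section
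\ref{sec_model} we prove the second, which counts solutions in the model. In
Section \ref{sec_hua} we determine how many squares of primes are needed to
represent all large integers. The Appendix contains the proofs of two
technical lemmas of a standard kind.

\section{Proof of Solvability}\label{sec_proof}

\noindent\textbf{Notation:} \textit{Throughout, $n$ is sufficiently large and
\[
N=\lfloor\sqrt n\rfloor,\qquad L=\log n,\qquad k=\lceil 30\log L\rceil ,
\]
so that $2^k\ge L^{20}$. The letter $p$ denotes a prime, $\E$ denotes an
average over a finite set, and $e(z)=e^{2\pi iz}$. We write $\tau$ for the
divisor function and $r(m)$ for the number of $u\in\Z[i]$ with $|u|^2=m$.
Recall that $r(m)\le4\tau(m)$ for $m\ge1$. Implied constants are absolute
unless stated otherwise.}

\begin{definition}
A pair $(q_1,q_2)$ of natural numbers is \textbf{admissible} if the following
conditions hold, where $q=q_1q_2$:

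\textup{(a)} $q$ is squarefree, $(q,n)=1$ and $q\le\exp(\sqrt L)$;

\textup{(b)} each of $q_1,q_2$ has exactly $k$ prime factors;

\textup{(c)} every prime $p\mid q$ satisfies $p\equiv1\pmod4$ and $p>L^2$.
\end{definition}

Fix an admissible pair. For each $p\mid q$ choose a Gaussian prime $\pi_p$ of
norm $p$. For $j=1,2$ let $G_j$ be the set of all products
$\prod_{p\mid q_j}\rho_p$ with $\rho_p\in\{\pi_p,\overline{\pi_p}\}$. It
consists of $2^k$ pairwise non-associate elements of norm $q_j$. Put
\[
\Omega=\{(u,v)\in\Z[i]^2 \,:\, q_1|u|^2+q_2|v|^2=n\}.
\]
For $f_1,\ldots,f_4:[N]\to\R$ we define
\begin{multline*}
T(f_1,f_2,f_3,f_4)=\E_{\gamma_1\in G_1}\ \E_{\gamma_2\in G_2}\
\sum_{(u,v)\in\Omega} f_1(\re(\gamma_1u))\,f_2(\im(\gamma_1u))\\
\times f_3(\re(\gamma_2v))\,f_4(\im(\gamma_2v)),
\end{multline*}
and we abbreviate $T(f)=T(f,f,f,f)$. For fixed $\gamma_1,\gamma_2$ the inner
sum is the sum of $\prod_i f_i(x_i)$ over the integer solutions of
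(\ref{lagrange}) which satisfy
\begin{equation}\label{divis}
\gamma_1\mid x_1+ix_2,\qquad \gamma_2\mid x_3+ix_4 .
\end{equation}

The theorems rest on the following two propositions.

\begin{prop}\label{control}
Let $(q_1,q_2)$ be admissible, let $f_1,\ldots,f_4:[N]\to[-1,1]$, and put
$\eta=\min_i\|f_i\|_{U^3[N]}$. Then
\[
|T(f_1,f_2,f_3,f_4)|\ll\frac nq\,L^{7/2}\left(2^{-k}+q^6\eta\right)^{1/2}.
\]
\end{prop}

\begin{prop}\label{model}
Let $(q_1,q_2)$ be admissible.

\textup{(a)} If $8\nmid n$, then $T(1_{[N]})\gg n/q$.

\textup{(b)} If $n\equiv4\pmod{24}$ and $(q,\kappa)=1$, then
$T(\Lambda^\sharp)\gg n/q$.
\end{prop}

We first derive the theorems. Proposition \ref{control} will be used in the
following form.

\begin{corollary}\label{compare}
Let $(q_1,q_2)$ be admissible, and let $f,g:[N]\to[0,L]$ satisfy
$\|f-g\|_{U^3[N]}\le q^{-6}L^{-20}$. Then
\[
|T(f)-T(g)|\ll\frac nq\,L^{-5/2}.
\]
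\end{corollary}

\begin{proof}
The difference $T(f)-T(g)$ equals
\[
T(f-g,f,f,f)+T(g,f-g,f,f)+T(g,g,f-g,f)+T(g,g,g,f-g).
\]
Divide each function by $L$ and apply Proposition \ref{control}. Each of the
four terms is $O\big(L^4\cdot(n/q)L^{7/2}L^{-10}\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\vartheta(x)=\log x$ if $x\in[N]$ is prime, and $\vartheta(x)=0$
otherwise. On $[N]$ the function $\Lambda-\vartheta$ is bounded by $L$ and is
supported on $O(\sqrt N)$ points. Since
$\|1_{[N]}\|_{U^3(\Z)}^8\asymp N^4$, we get
$\|\Lambda-\vartheta\|_{U^3[N]}\ll LN^{-1/16}$. We may assume that
$c\le\frac12$ in Theorem \ref{leng}. Then
\begin{equation}\label{theta}
\|\vartheta-\Lambda^\sharp\|_{U^3[N]}\ll\exp(-L^c/3).
\end{equation}
Both $\vartheta$ and $\Lambda^\sharp$ take values in $[0,L]$, because
$0<x^{\beta-1}\le1$ and $W/\varphi(W)\asymp\log Q$.

Let $\mathcal P$ be the set of primes $p\equiv1\pmod 4$ such that
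\[
L^2<p\le\exp(L^{c/2}),\qquad p\nmid n\kappa .
\]
At most $2L$ primes larger than $L^2$ divide $n\kappa$. So Mertens' theorem
for the class $1$ modulo $4$ gives
\begin{equation}\label{mertens}
\sum_{p\in\mathcal P}\frac1p=\Big(\frac c4+o(1)\Big)\log L .
\end{equation}
In particular $|\mathcal P|\ge L^2\ge2k$.

Choose any $2k$ distinct primes from $\mathcal P$, and split them into two
groups of $k$ primes, with products $q_1$ and $q_2$. Then
$q\le\exp(2kL^{c/2})\le\exp(L^{2c/3})$, so the pair $(q_1,q_2)$ is admissible.
By (\ref{theta}), Corollary \ref{compare} applies to $\vartheta$ and
$\Lambda^\sharp$. Together with Proposition \ref{model}(b) it gives
\begin{equation}\label{positive}
T(\vartheta)=T(\Lambda^\sharp)+O\Big(\frac nq L^{-5/2}\Big)\gg\frac nq .
\end{equation}
Thus (\ref{lagrange}) has a solution in primes.

Let $\mathcal R$ be the set of all solutions in primes. It remains to bound
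$|\mathcal R|$ from below. By (\ref{positive}), for each pair $(q_1,q_2)$ as
above there are $\gg n/(qL^4)$ solutions $x\in\mathcal R$ with
$q_1\mid x_1^2+x_2^2$ and $q_2\mid x_3^2+x_4^2$. By (\ref{mertens}), the sum
of $1/q$ over all these pairs is at least
\[
\frac1{(k!)^2}\Big(\sum_{p\in\mathcal P}\frac1p-\frac{2k}{L^2}\Big)^{2k}
\ge\Big(\frac{c\log L}{5k}\Big)^{2k}
\ge\Big(\frac c{200}\Big)^{2k}\ge L^{-C_1},
\]
where $C_1$ is an absolute constant. Therefore
\[
\sum_{x\in\mathcal R}\tau(x_1^2+x_2^2)\,\tau(x_3^2+x_4^2)\gg nL^{-C_1-4}.
\]
On the other hand, the sum of the squares of these summands is at most
\[
\sum_{0<m<n}r(m)\tau(m)^2\,r(n-m)\tau(n-m)^2
\le16\sum_{m\le n}\tau(m)^6\ll nL^{63}.
\]
The Cauchy--Schwarz inequality now gives $|\mathcal R|\gg nL^{-2C_1-71}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
The interval $(L^2,L^3]$ contains $2k$ primes $p\equiv1\pmod4$ which do not
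divide $n$. They give an admissible pair with $q\le\exp(200(\log L)^2)$. Since
$\log\log N=\log L+O(1)$, Corollary \ref{compare} applies to $1_{A\cap[N]}$
and $\delta1_{[N]}$. Hence
\[
T(1_{A\cap[N]})=\delta^4\,T(1_{[N]})+O\Big(\frac nqL^{-5/2}\Big).
\]
By Proposition \ref{model}(a) this is positive for large $n$.
\end{proof}

For the proof of Proposition \ref{control} we need one fact about the linear
patterns (\ref{pattern}). It is a quantitative counterpart, for four forms, of
the main proposition of \cite[Section 2]{fish}. We prove it in the Appendix.

\begin{lemma}\label{linear}
Let $B\in\N$, and let $\psi_j(s,t)=a_js+b_jt+c_j$ $(1\le j\le4)$ have integer
coefficients with $|a_j|,|b_j|\le B$. Suppose that $a_ib_j-a_jb_i\ne0$
whenever $i\ne j$. Then for all $f_1,\ldots,f_4:[N]\to[-1,1]$
\[
\Big|\sum_{s,t\in\Z}\ \prod_{j=1}^4f_j(\psi_j(s,t))\Big|
\ll B^4N^2\min_j\|f_j\|_{U^3[N]} .
\]
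\end{lemma}

\begin{proof}[Proof of Proposition \ref{control}]
By the symmetry between $(f_1,f_2,q_1)$ and $(f_3,f_4,q_2)$ we may assume that
the minimum $\eta$ is attained by $f_1$ or by $f_2$. Put
\[
F(z)=f_1(\re z)f_2(\im z),\qquad \Phi(u)=\E_{\gamma\in G_1}F(\gamma u),
\]
and
\[
U=\{u\in\Z[i] \,:\, q_1|u|^2\equiv n \!\!\pmod{q_2}\}.
\]
Let $\nu(u)$ be the number of $v$ with $(u,v)\in\Omega$. It vanishes outside
$U$. Since $|f_3|,|f_4|\le1$, we have
\begin{equation}\label{cs}
|T(f_1,f_2,f_3,f_4)|\le\sum_{u\in U}\nu(u)|\Phi(u)|
\le\Big(\sum_{u}\nu(u)^2\Big)^{1/2}\Big(\sum_{u\in U}\Phi(u)^2\Big)^{1/2}.
\end{equation}

\noindent THE FIRST SUM. Since $(q,n)=1$, no point of $\Omega$ has $u=0$ or
$v=0$. Hence
\[
\sum_u\nu(u)^2=\sum_{\substack{a,b\ge1\\ q_1a+q_2b=n}}r(a)r(b)^2
\ll\sum_{\substack{a,b\ge1\\ q_1a+q_2b=n}}\big(\tau(a)^3+\tau(b)^3\big).
\]
Here $a\le n/q_1$ lies in a fixed reduced class modulo $q_2$, and $b\le n/q_2$
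lies in a fixed reduced class modulo $q_1$. By a theorem of Shiu \cite{shiu},
the sum of $\tau(m)^3$ over the integers $m\le X$ in a reduced class modulo
$d\le\sqrt X$ is $O\big(d^{-1}X(\log X)^7\big)$. Therefore
\begin{equation}\label{first}
\sum_u\nu(u)^2\ll\frac nq\,L^7 .
\end{equation}

\noindent THE SECOND SUM. We have
\[
\sum_{u\in U}\Phi(u)^2=\E_{\gamma,\gamma'\in G_1}\
\sum_{u\in U}F(\gamma u)F(\gamma'u).
\]
If $p\equiv1\pmod4$, then every nonzero element of $\F_p$ has exactly $p-1$
representations in the form $s^2+t^2$. So $U$ is a union of
$\varphi(q_2)\le q_2$ cosets of $q_2\Z[i]$.

Suppose that $\gamma=\gamma'$. The function $F(\gamma u)$ is supported in the
disc $|u|^2\le2n/q_1$. The radius of this disc exceeds $q_2$, so it contains
$O(n/(q_1q_2^2))$ points of each coset. Thus the sum over $U$ is $O(n/q)$. The
pairs with $\gamma=\gamma'$ form a proportion $2^{-k}$ of all pairs.

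Suppose that $\gamma\ne\gamma'$. Put
\[
(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=(\gamma,-i\gamma,\gamma',-i\gamma').
\]
On a coset $u=u_0+q_2(s+it)$ we have
\[
F(\gamma u)F(\gamma'u)=f_1(\psi_1)f_2(\psi_2)f_1(\psi_3)f_2(\psi_4),
\qquad \psi_j(s,t)=\re(\alpha_ju).
\]
The coefficients of $s$ and $t$ in $\psi_j$ are at most $q_2\sqrt{q_1}\le q$
in absolute value. The linear parts of $\psi_j$ and $\psi_l$ are proportional
only if $\alpha_j/\alpha_l$ is real. All the $\alpha_j$ have the same modulus,
so this would mean that $\alpha_j=\pm\alpha_l$. For $j\ne l$ this is
impossible, because $\gamma$ and $\gamma'$ are not associates. By Lemma
\ref{linear}, each coset contributes $O(q^4n\eta)$. Hence the sum over $U$ is
$O(q^5n\eta)$.

Combining the two cases, we get
\begin{equation}\label{second}
\sum_{u\in U}\Phi(u)^2\ll\frac nq\left(2^{-k}+q^6\eta\right).
\end{equation}
The proposition follows from (\ref{cs}), (\ref{first}) and (\ref{second}).
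\end{proof}

\section{Solutions within the model}\label{sec_model}

In this section we prove Proposition \ref{model}. We assume throughout that
$8\nmid n$. Let
\[
\cS=\{x\in\Z^4 \,:\, |x|^2=n,\ \gcd(x_1,x_2,x_3,x_4)=1\}.
\]
Jacobi's four-square formula and M\"obius inversion give
\begin{equation}\label{jacobi}
|\cS|=c_n\,n\prod_{p\mid n,\ p>2}\Big(1+\frac1p\Big)\ge4n,
\end{equation}
where $c_n=8$, $12$ or $4$ according as $n$ is odd, $n\equiv2\pmod 4$ or
$n\equiv4\pmod8$. For $b\in(\Z/8\Z)^4$ let $\cS_b$ be the set of $x\in\cS$
with $x\equiv b\pmod8$. For an odd prime $p$ put
\[
V_p=\{a\in\F_p^4\setminus\{0\} \,:\, a_1^2+a_2^2+a_3^2+a_4^2=n\},\qquad
V_p^*=\{a\in V_p \,:\, a_1a_2a_3a_4\ne0\}.
\]
For odd squarefree $d$ we regard $V_d=\prod_{p\mid d}V_p$ as a set of residue
classes modulo $d$. Every point of $\cS$ reduces to a point of $V_d$. If $P$
is a real polynomial on $\R^4$, then $\overline P$ denotes its mean value over
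the unit sphere.

Our main tool is the equidistribution of $\cS$ on the sphere and in residue
classes. The method is classical, but we need uniformity in the modulus, so we
give a proof in the Appendix.

\begin{lemma}\label{equid}
For every real polynomial $P$ on $\R^4$ there is a constant $C_P$ such that
for all odd squarefree $d$, all $a\in V_d$ and all $b\in(\Z/8\Z)^4$
\[
\sum_{\substack{x\in\cS_b\\ x\equiv a\ (\mathrm{mod}\ d)}}P(x/\sqrt n)
=\overline P\,\frac{|\cS_b|}{|V_d|}+O_P\big(d^{C_P}n^{4/5}\big).
\]
\end{lemma}

We also need the following local densities.

\begin{lemma}\label{local}
Let $p$ be an odd prime, and put $g(p)=1-|V_p^*|/|V_p|$.

\textup{(a)} We have $g(p)=4/p+O(p^{-2})$. If $n\equiv4\pmod{24}$, then
$g(p)\le1-p^{-4}$.

\textup{(b)} Suppose that $p\nmid n$ and that $\iota\in\F_p$ satisfies
$\iota^2=-1$. Then the points of $V_p^*$ with $a_1+\iota a_2=0$ make up a
proportion at least $p^{-1}(1-6/p)$ of $V_p$.

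\textup{(c)} Suppose that $p$ exceeds a suitable absolute constant, and let
$\epsilon_1,\ldots,\epsilon_4\in\{\pm1\}$. Then the points of $V_p^*$ with
$\big(\frac{a_i}p\big)=\epsilon_i$ for all $i$ make up a proportion at least
$1/20$ of $V_p$.
\end{lemma}

\begin{proof}
The standard count of points on a quadric gives $|V_p|=p^3-p$ if $p\nmid n$,
and $|V_p|=p^3+p^2-p-1$ if $p\mid n$.

(a) There are $p^2+O(p)$ points of $V_p$ at which a given coordinate vanishes,
and $O(p)$ points at which two given coordinates vanish. This gives the
formula for $g(p)$. For the inequality it is enough to show that $V_p^*$ is
not empty. If $p=3$, then it contains $(1,1,1,1)$. Let $p\ge5$. By the
Cauchy--Davenport theorem, the sums of four nonzero squares cover at least
$\min(p,2p-5)=p$ elements of $\F_p$.

(b) There are $p-1$ choices of $(a_1,a_2)$, and each has $a_1^2+a_2^2=0$. The
equation $a_3^2+a_4^2=n$ has $p-1$ solutions, of which at most four have
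$a_3a_4=0$. So the proportion is at least
\[
\frac{(p-1)(p-5)}{p^3-p}=\frac{p-5}{p(p+1)}\ge\frac1p\Big(1-\frac6p\Big).
\]

(c) The number of these points is
\[
\frac1p\sum_{t\in\F_p}e(-tn/p)\prod_{i=1}^4\
\sum_{(\frac ap)=\epsilon_i}e(ta^2/p).
\]
Choose $z_i$ with $\big(\frac{z_i}p\big)=\epsilon_i$. The $i$-th inner sum
equals $\frac12\sum_{y\ne0}e(tz_i^2y^4/p)$. For $t\neq0$ this is $O(\sqrt p)$
by the bound for Gauss sums. Hence the number of points is $p^3/16+O(p^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
By the Stone--Weierstrass theorem we can fix, once and for all, a real
polynomial $P$ with $\overline P>0$ such that on the unit sphere
\begin{equation}\label{minorant}
P\le1_{(0,\infty)^4}.
\end{equation}

Fix $\gamma_1\in G_1$ and $\gamma_2\in G_2$. It is enough to bound the inner
sum in the definition of $T$ from below. The conditions (\ref{divis}) amount
to one congruence for each $p\mid q$. This congruence is
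$x_1+\iota_px_2\equiv0\pmod p$ if $p\mid q_1$, and
$x_3+\iota_px_4\equiv0\pmod p$ if $p\mid q_2$, where
$\iota_p^2\equiv-1\pmod p$. Let $Y$ be the set of classes in
$\prod_{p\mid q}V_p^*$ which satisfy these congruences. By Lemma
\ref{local}(b),
\begin{equation}\label{Ydensity}
\frac{|Y|}{|V_q|}\ge\frac1q\Big(1-\frac6{L^2}\Big)^{2k}\ge\frac1{2q}.
\end{equation}

\noindent PART (a). A solution of (\ref{lagrange}) with positive coordinates
lies in $[N]^4$. By (\ref{minorant}) and Lemma \ref{equid}, the number of such
solutions which satisfy (\ref{divis}) is at least
\[
\sum_{\substack{x\in\cS\\ x\bmod q\,\in Y}}P(x/\sqrt n)
=\overline P\,\frac{|Y|}{|V_q|}\,|\cS|+O\big(q^{C_P+4}n^{4/5}\big).
\]
This is $\gg n/q$ by (\ref{jacobi}) and (\ref{Ydensity}), since $q=n^{o(1)}$.

\medskip
\noindent PART (b). Now $n\equiv4\pmod8$, so all coordinates of the points of
$\cS$ are odd. Let $\kappa_0$ be the odd part of $\kappa$. The conductor of a
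primitive real character has squarefree odd part and is not divisible by $16$.
So $\kappa_0$ is squarefree and $\kappa\mid8\kappa_0$.

Let $\mathcal A$ be the set of all $x\in\cS$ such that $x\bmod q\in Y$ and, if
there is an exceptional zero,
\begin{equation}\label{chi}
\chi(x_1)=\chi(x_2)=\chi(x_3)=\chi(x_4)=-1 .
\end{equation}
Let $\mathcal A^*$ be the set of $x\in\mathcal A$ with $(x_1x_2x_3x_4,W)=1$.
If $x\in\mathcal A^*$ has positive coordinates, then
$\Lambda^\sharp(x_i)\ge W/\varphi(W)\gg\log Q$ for each $i$. Moreover,
$\Lambda^\sharp\ge0$ everywhere. In view of (\ref{minorant}), it is therefore
enough to prove that
\begin{equation}\label{goal}
\sum_{x\in\mathcal A^*}P(x/\sqrt n)\gg\frac n{q(\log Q)^4}.
\end{equation}

We begin with the size of $\mathcal A$. Let $b\in(\Z/8\Z)^4$ have odd
coordinates. For $x\in\cS_b$ the condition (\ref{chi}) says that
$x\bmod\kappa_0$ belongs to a certain set $Z_b\subset V_{\kappa_0}$. If there
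is no exceptional zero, then $Z_b=V_1$ is a single point. We claim that
\begin{equation}\label{Zdensity}
\frac{|Z_b|}{|V_{\kappa_0}|}\ge\frac1{20}\prod_{p\mid\kappa_0}(1-g(p)).
\end{equation}
We may assume that the exceptional zero exists. A fixed $L$-function has no
zeros in some neighbourhood of $1$, so $\kappa$ tends to infinity with $n$.
Hence so does the largest prime factor $\ell$ of $\kappa_0$. The character
$\chi$ is the product of a character modulo a divisor of $8$ and of the
Legendre symbols modulo the primes $p\mid\kappa_0$. For each $p\mid\kappa_0$
other than $\ell$, choose $x\bmod p\in V_p^*$ arbitrarily. Then (\ref{chi})
prescribes the four symbols $\big(\frac{x_i}{\ell}\big)$. So (\ref{Zdensity})
follows from Lemma \ref{local}(c).

Put
\[
X=\frac{|Y|}{|V_q|}\sum_b\frac{|Z_b|}{|V_{\kappa_0}|}\,|\cS_b| .
\]
By (\ref{jacobi}), (\ref{Ydensity}) and (\ref{Zdensity}),
\begin{equation}\label{Xbound}
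X\gg\frac nq\prod_{p\mid\kappa_0}(1-g(p)).
\end{equation}

The coordinates of the points of $\mathcal A$ are already coprime to
$2q\kappa_0$. Let $W'$ be the product of the primes $p<Q$ which do not divide
$2q\kappa_0$, and put $D=\exp(\sqrt L)$. Suppose that $d\mid W'$ and $d<D$.
Then $q\kappa_0d$ is odd, squarefree and at most $\exp(3\sqrt L)$. We sum
Lemma \ref{equid} over the relevant classes modulo $8q\kappa_0d$. For every
fixed polynomial $R$ this gives
\begin{equation}\label{level}
\sum_{\substack{x\in\mathcal A\\ d\mid x_1x_2x_3x_4}}R(x/\sqrt n)
=\overline R\,X\prod_{p\mid d}g(p)+O_R\big(n^{5/6}\big).
\end{equation}
By Lemma \ref{local}(a) we have $0\le g(p)<1$, and there is an absolute
constant $K$ such that
\[
\prod_{\substack{y\le p<z\\ p\mid W'}}(1-g(p))^{-1}
\le K\Big(\frac{\log z}{\log y}\Big)^4\qquad(2\le y<z).
\]
So, if $R\ge0$ on the unit sphere, we have a sieve problem of dimension $4$
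with nonnegative weights. The fundamental lemma of the sieve
\cite[Chapter 6]{opera} gives
\begin{equation}\label{sifted}
\sum_{x\in\mathcal A^*}R(x/\sqrt n)
=\big(1+O(e^{-\log D/\log Q})\big)\,\overline R\,X\prod_{p\mid W'}(1-g(p))
+O_R\big(Dn^{5/6}\big).
\end{equation}
Note that $\log D/\log Q\to\infty$.

Let $P_0$ be the maximum of $|P|$ on the unit sphere. We apply (\ref{sifted})
with $R=P+P_0$ and with $R=P_0$, and subtract. The result is
\[
\sum_{x\in\mathcal A^*}P(x/\sqrt n)
=\big(\overline P+o(1)\big)X\prod_{p\mid W'}(1-g(p))+O\big(Dn^{5/6}\big).
\]
Since $\kappa_0\le Q$, the bound (\ref{Xbound}) and Lemma \ref{local}(a) show
that the main term is
\[
\gg\frac nq\prod_{2<p\le Q}(1-g(p))\gg\frac n{q(\log Q)^4}.
\]
The last quantity is $n^{1-o(1)}$, while the error term is $n^{5/6+o(1)}$.
This proves (\ref{goal}).
\end{proof}

\section{Comparison with Hua's Theorem}\label{sec_hua}

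Hua's theorem on five squares follows from Theorem \ref{main}, and one of the
five primes may be taken to be $5$. A well-known consequence of Hua's theorem
is that every large integer is a sum of at most nine squares of primes. We can
now determine the least number of summands which suffices.

\begin{prop}
Every sufficiently large integer is a sum of at most eight squares of primes.
The integers which are not sums of at most seven squares of primes have
positive lower density.
\end{prop}

\begin{proof}
By inspection, each of the numbers $0,1,\ldots,23$ is a sum of at most four
terms from $\{1,4,9\}$. These are the residues of $5^2$, $2^2$ and $3^2$
modulo $24$. So from any large integer we can subtract at most four of these
three squares and obtain a number congruent to $4$ modulo $24$. Theorem
\ref{main} now gives the first statement.

For the second statement let $n\equiv91\pmod{120}$, that is,
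$n\equiv19\pmod{24}$ and $n\equiv1\pmod5$. Suppose that $n$ is a sum of $a$
copies of $2^2$, $b$ copies of $3^2$ and $j$ squares of primes $p\ge5$, where
$a+b+j\le7$. Then
\[
4a+9b+j\equiv19\pmod{24}.
\]
If $j\ge3$, then the left side is at most $39$, so it equals $19$. The only
possibility is $(a,b,j)=(4,0,3)$. In this case $n-16$ is a multiple of $5$ and
a sum of three squares of primes. Since $\pm1\pm1\pm1\not\equiv0\pmod5$, one
of these primes is $5$.

In all cases, then, at most two of the primes in the representation exceed
$5$. Only $O(X/(\log X)^2)$ integers up to $X$ have such a representation.
Hence almost all $n\equiv91\pmod{120}$ need eight squares.
\end{proof}

\section{Appendix}

Here we prove Lemmas \ref{linear} and \ref{equid}. The first is the
generalized von Neumann inequality (compare \cite{gowers,green-tao}), with the
dependence on the coefficients made explicit.

\begin{proof}[Proof of Lemma \ref{linear}]
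By symmetry it is enough to prove the bound with $\|f_1\|_{U^3[N]}$ on the
right. We may assume that some term of the sum is nonzero and, after a
translation, that it is the term with $s=t=0$. Then $1\le c_j\le N$ for all
$j$. By Cramer's rule, every nonzero term has $|s|,|t|\le R$, where $R=2BN$.

Choose a prime $p$ with $100B^2N\le p\le200B^2N$, and regard the $f_j$ as
functions on $\F_p$. On $\F_p$ put
\[
\phi=\frac1{2R+1}\,1_{[-2R,2R]}*1_{[-R,R]} .
\]
This function equals $1$ on $[-R,R]$ and vanishes outside $[-3R,3R]$. By
Parseval's identity and the Cauchy--Schwarz inequality, it has an expansion
$\phi(s)=\sum_\xi\widehat\phi(\xi)e(\xi s/p)$ with
$\sum_\xi|\widehat\phi(\xi)|\le\sqrt2$. For $|s|,|t|\le3R$ we have
$|\psi_j(s,t)|\le13B^2N<p/2$. Hence our sum equals
\[
\sum_{s,t\in\F_p}\phi(s)\phi(t)\prod_{j=1}^4f_j(\psi_j(s,t)).
\]

The determinants $a_ib_j-a_jb_i$, $i\ne j$, are nonzero modulo $p$. In
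particular, every character of $\F_p^2$ is a product of a unimodular function
of $\psi_2$ and a unimodular function of $\psi_3$. Expanding $\phi(s)\phi(t)$,
we see that our sum is bounded in absolute value by
\begin{equation}\label{cyclic}
2p^2\,\Big|\E_{z\in\F_p^2}f_1(\psi_1(z))\prod_{j=2}^4g_j(\psi_j(z))\Big|
\end{equation}
for some complex functions $g_j$ with $|g_j|\le1$.

Replace $z$ by $z+\sum_{j=2}^4h_j(-b_j,a_j)$ and average over
$h_2,h_3,h_4\in\F_p$. The factor containing $g_j$ does not depend on $h_j$.
The argument of $f_1$ becomes $\psi_1(z)+\sum_jD_jh_j$, where all $D_j\ne0$.
Three applications of the Cauchy--Schwarz inequality, one for each $h_j$,
remove the $g_j$. They bound the absolute value of the average in
(\ref{cyclic}) by
\[
\Big(\E_{x\in\F_p}\ \E_{h\in\F_p^3}\ \prod_{\omega\in\{0,1\}^3}
f_1(x+\omega\cdot h)\Big)^{1/8}
=p^{-1/2}\|f_1\|_{U^3(\Z)}\le\|f_1\|_{U^3[N]} .
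\]
Here the equality holds because $p>2N$, and the inequality holds because
$\|1_{[N]}\|_{U^3(\Z)}\le N^{1/2}$. Since $p^2\ll B^4N^2$, the lemma follows.
\end{proof}

We derive Lemma \ref{equid} from an estimate for the coefficients of theta
series. For $M\in\N$, $\xi\in(\Z/M\Z)^4$ and a polynomial $H$, put
\[
r_H(m;\xi)=\sum_{\substack{x\in\Z^4,\ |x|^2=m\\
x\equiv\xi\ (\mathrm{mod}\ M)}}H(x/\sqrt m),\qquad m\in\N .
\]
Let $O_4$ be the orthogonal group of the form $|x|^2$. The group
$\prod_pO_4(\Z_p)$ acts on $(\Z/M\Z)^4$ for every $M$.

\begin{lemma}\label{cusp}
\textup{(a)} Let $H$ be a homogeneous harmonic polynomial of degree $j\ge1$.
Then $r_H(m;\xi)\ll_HM^{O_j(1)}m^{4/5}$.

\textup{(b)} If $\xi$ and $\xi'$ lie in the same orbit of $\prod_pO_4(\Z_p)$,
then
\[
r_1(m;\xi)-r_1(m;\xi')\ll M^{O(1)}m^{4/5}.
\]
\end{lemma}

\begin{proof}
In case (b) put $H=1$ and $j=0$. Implied constants in this proof may depend on
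$H$. Let $w=j+2$ and $K=4M^2$. By \cite[Proposition 2.1]{shimura}, the series
\[
\theta_\xi(z)=\sum_{x\equiv\xi\ (\mathrm{mod}\ M)}H(x)\,e(|x|^2z)
\]
is a holomorphic modular form of weight $w$ for $\Gamma_1(K)$. Put
$F=\theta_\xi$ in case (a), and $F=\theta_\xi-\theta_{\xi'}$ in case (b).
Estimating the series termwise, we get
\begin{equation}\label{trivial}
|F(z)|\ll1+y^{-2-j/2},\qquad y=\im z .
\end{equation}

First we check that $F$ is a cusp form. This means that
$y^wF(\alpha+iy)\to0$ as $y\to0$, for every rational $\alpha$. In case (a) it
follows from (\ref{trivial}). In case (b) let $\alpha$ have denominator $l$.
Splitting the series into classes modulo $Ml$, we find that
\[
\lim_{y\to0}y^2\theta_\xi(\alpha+iy)=\frac1{4(Ml)^4}
\sum_{\substack{a\in(\Z/Ml\Z)^4\\ a\equiv\xi\ (\mathrm{mod}\ M)}}
e(\alpha|a|^2).
\]
The action of $\prod_pO_4(\Z_p)$ preserves $|a|^2$ modulo $l$. So this limit
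is the same for $\xi$ and for $\xi'$, as required.

Next we show that
\begin{equation}\label{sup}
\sup_z\,y^{w/2}|F(z)|\ll K^{5w}.
\end{equation}
It is enough to bound $y^{w/2}|F_\sigma(z)|$ for $y\ge\sqrt3/2$ and
$\sigma\in SL_2(\Z)$, where $F_\sigma(z)=(sz+t)^{-w}F(\sigma z)$ and $(s,t)$
is the bottom row of $\sigma$. The function $F_\sigma$ depends only on $(s,t)$
modulo $K$, so we may assume that $1\le s\le K$ and $|t|\le2K^2$. On the
segment $\im z=\frac12$, $0\le\re z\le K$ we then have $|sz+t|\ge\frac12$ and
$\im(\sigma z)\gg K^{-4}$. By (\ref{trivial}), $|F_\sigma|\ll K^{4w}$ on this
segment. Hence the coefficients of the expansion
$F_\sigma(z)=\sum_{m\ge1}b_m\,e(mz/K)$ satisfy $b_m\ll K^{4w}e^{\pi m/K}$. For
$y\ge\sqrt3/2$ we have $y-\frac12\ge y/3$, and therefore
\[
|F_\sigma(z)|\ll K^{4w}\sum_{m\ge1}e^{-2\pi my/(3K)}\ll K^{4w}(K/y)^w .
\]
This proves (\ref{sup}).

Write $F=\sum_\psi F_\psi$, where $\psi$ runs over the characters modulo $K$
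and $F_\psi\in S_w(\Gamma_0(K),\psi)$. Each $F_\psi$ is an average of
unimodular multiples of the functions $F_\sigma$, $\sigma\in\Gamma_0(K)$. So
it also satisfies (\ref{sup}), and its Petersson norm is $\ll K^{O(w)}$.

Let $f=\sum a_f(m)e(mz)$ run over an orthonormal basis of
$S_w(\Gamma_0(K),\psi)$. Petersson's formula \cite[Proposition 14.5]{ik} gives
\[
m^{1-w}\sum_f|a_f(m)|^2\ll1+\sum_{K\mid l}\frac{|S_\psi(m,m;l)|}{l}\,
\Big|J_{w-1}\Big(\frac{4\pi m}l\Big)\Big| .
\]
The twisted Kloosterman sums satisfy the Weil bound
\[
|S_\psi(m,m;l)|\le\tau(l)\,(m,l)^{1/2}\,l^{1/2}K^{1/2}
\]
(see \cite[Theorem 9.2]{knightly-li}). Since $w\ge2$, we also have
$J_{w-1}(y)\ll\min(1,y)\le y^{1/2+\varepsilon}$ for
$0<\varepsilon\le\frac12$. So the right side above is
$O_\varepsilon(K^{1/2}m^{1/2+2\varepsilon})$. By the Cauchy--Schwarz
inequality, the $m$-th coefficient of each $F_\psi$, and hence that of $F$, is
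\[
\ll_\varepsilon K^{O(w)}m^{(w-1)/2+1/4+\varepsilon}
=K^{O(w)}m^{j/2+3/4+\varepsilon}.
\]
It remains to divide by $m^{j/2}$ and to take $\varepsilon=1/20$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{equid}]
We may assume that $b$ has an odd coordinate, since otherwise $\cS_b$ is
empty. Put $M=8d$, and let $\xi_a$ be the class modulo $M$ which reduces to
$b$ modulo $8$ and to $a$ modulo $d$. The greatest common divisor of the
coordinates of any point of this class is coprime to $M$. So M\"obius
inversion gives
\begin{equation}\label{mobius}
\sum_{\substack{x\in\cS_b\\ x\equiv a\ (\mathrm{mod}\ d)}}P(x/\sqrt n)
=\sum_{\substack{h^2\mid n\\ (h,M)=1}}\mu(h)\,r_P(n/h^2;h^{-1}\xi_a).
\end{equation}

On the unit sphere, $P$ is the sum of the constant $\overline P$ and finitely
many homogeneous harmonic polynomials of positive degree. By Lemma
\ref{cusp}(a) and the convergence of $\sum h^{-8/5}$, each of the latter
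contributes $O_P(d^{O_P(1)}n^{4/5})$ to (\ref{mobius}). It remains to treat
$P=1$.

Let $a,a'\in V_d$. For $p\mid d$, their reductions are nonzero vectors of
$\F_p^4$ on which the form $|x|^2$ takes the same value. By Witt's theorem,
some element of $O_4(\F_p)$ maps one to the other. This element is a product
of reflections in anisotropic vectors, so it lifts to $O_4(\Z_p)$. At the
primes $p\nmid d$ we take the identity. We obtain an element of
$\prod_pO_4(\Z_p)$ which maps $h^{-1}\xi_a$ to $h^{-1}\xi_{a'}$ for every $h$
coprime to $M$.

By (\ref{mobius}) and Lemma \ref{cusp}(b), the numbers of points of $\cS_b$ in
the classes $a$ and $a'$ differ by $O(d^{O(1)}n^{4/5})$. Every point of
$\cS_b$ lies in some class $a'\in V_d$. Averaging over $a'$ completes the
proof.
\end{proof}

\end{document}
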